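\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Free product superrigidity]{A free product superrigidity result\\ for amenable type III factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a free product of copies of the amenable type III$_1$ factor with respect to weakly mixing states remembers the number of components and the states as a bare von Neumann algebra, provided that its modular flow is rigid. This holds for generic states, and such a factor has only the obvious free product decompositions. We also extend Ueda's free product pair rigidity to all states that are not almost periodic.
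\end{abstract}
\maketitle

\section{Introduction}

A free product is built from a family of von Neumann algebras and a family of states, and one would like to know which of these data survive in the resulting algebra. The Kurosh-type theorems of Ozawa \cite{Oz06}, Ioana--Peterson--Popa \cite{IPP}, Peterson \cite{Pe}, Asher \cite{As} and Houdayer--Ueda \cite{HUb} recover suitable non-amenable components. Amenable components, in contrast, tend to disappear. Their tracial free products are interpolated free group factors \cite{Dy}, which are all isomorphic according to the recent preprint \cite{OAI}. Many almost periodic ones are free Araki--Woods factors that do not depend on the number of components \cite{HN}. That number is known to be an invariant for non-separable abelian components \cite{BDIP}.

In the separable setting, Ueda \cite{Ue16} considered finite free products of the amenable type III$_1$ factor $R_\infty$ with respect to weakly mixing states. He proved that a \emph{state-preserving} isomorphism between two of them permutes the components. Our purpose is to remove the assumption that the states are preserved, and to weaken weak mixing as far as possible.

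\medskip
Throughout, von Neumann algebras other than ultrapowers and biduals have separable preduals, and the states we put on them are faithful and normal. A free product has at least two and at most countably many components, none equal to $\C$. For faithful positive $\chi,\psi\in N_*$, let $\E(\chi,\psi)$ be the set of \emph{eigenoperators}, that is, of $x\in N$ such that for some $\lambda>0$
$$[D\chi:D\psi]_t\,\sigma_t^\psi(x)=\lambda^{it}x,\qquad t\in\R .$$
The $\sigma$-weakly closed span $P(\psi)$ of $\E(\psi,\psi)$ is a von Neumann algebra. The state $\psi$ is \emph{almost periodic} if $P(\psi)=N$. It is \emph{weakly mixing} if $P(\psi)=\C$, which is equivalent to triviality of the centralizer $N_\psi$. A family of states $(\varphi_i)_{i\in I}$ is \emph{rigid} if there is a sequence $t_n\to\infty$ with $\sigma^{\varphi_i}_{t_n}\to\mathrm{id}$ for every $i$. Here is our main result.

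\begin{theorem}\label{T1}
Let $(M,\varphi)=\bigstar_{i\in I}(M_i,\varphi_i)$, where $M_i\cong R_\infty$ and the $\varphi_i$ are weakly mixing. Let $(N,\psi)=\bigstar_{j\in J}(N_j,\psi_j)$ be an arbitrary free product, and let $\pi:M\to N$ be a $*$-isomorphism.
\begin{itemize}
\item[(1)] If $\psi\circ\pi=\varphi$, then there is a partition $I=\bigsqcup_{j\in J}I_j$ such that $N_j=\bigvee_{i\in I_j}\pi(M_i)$ for every $j$.
\item[(2)] If $(\varphi_i)_{i\in I}$ is rigid, then there is a unitary $w\in N$, unique up to a scalar, such that $\psi\circ\Ad w\circ\pi=\varphi$. Thus {\rm(1)} applies to $\Ad w\circ\pi$.
\end{itemize}
\end{theorem}

If the $N_j$ are amenable, each $I_j$ is a singleton, so (1) contains Ueda's theorem. Part (2) assumes nothing about $\pi$, the $N_j$ or the $\psi_j$. Its hypothesis holds for a dense $G_\delta$ set of families of states (Proposition \ref{P13}). By \cite{TU}, it says exactly that the continuous core of $M$ is not full. We have not been able to decide whether (2) holds without it; see section 5.

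The second result allows arbitrary states. Call $\chi$ and $\psi$ \emph{commensurable} if both the left supports and the right supports of the elements of $\E(\chi,\psi)$ have supremum $1$. For two weakly mixing states this means unitary conjugacy.

\begin{theorem}\label{T2}
Let $(M,\varphi)=\bigstar_{i\in I}(M_i,\varphi_i)$ and $(N,\psi)=\bigstar_{j\in J}(N_j,\psi_j)$ be free products of amenable type III factors. Let $I'\subset I$ and $J'\subset J$ consist of the indices whose states are not almost periodic. Let $\pi:M\to N$ be a $*$-isomorphism, and assume that
$$\text{{\rm(a)} }\ \psi\circ\pi=\varphi,\qquad\text{or}\qquad\text{{\rm(b)} }\ M_\varphi\text{ is not amenable}.$$
Then there are a unique bijection $\kappa:I'\to J'$ and unitaries $w_i\in N$ such that $w_i\pi(M_i)w_i^*=N_{\kappa(i)}$ for $i\in I'$. Moreover, $\Ad w_i\circ\pi$ carries $\varphi_i$ to a state commensurable with $\psi_{\kappa(i)}$.
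\end{theorem}

Condition (b) holds as soon as three of the $\varphi_i$ have non-trivial centralizer. The almost periodic indices must be discarded: if $\varphi_0$ is an infinite tensor product of states on matrix algebras, then the pair $(R_\infty,\varphi_0)^{\star m}$ is the same for all finite $m\geq2$ \cite[Theorem B]{HN}.

\begin{corollary}\label{C3}
Let $\varphi_0$ be a state on $R_\infty$ which is either {\rm(i)} weakly mixing and rigid, or {\rm(ii)} neither weakly mixing nor almost periodic. Then the factors $(R_\infty,\varphi_0)^{\star m}$, $2\leq m\leq\infty$, are pairwise non-isomorphic. In case {\rm(i)} their outer automorphism groups are $\mathrm{Aut}_{\varphi_0}(R_\infty)^m\rtimes\mathfrak{S}_m$.
\end{corollary}

As far as we know, these are the first pairwise non-isomorphic free powers of an amenable von Neumann algebra with separable predual.

\medskip
Let us describe the method. In place of the central sequences of \cite{Ue16} and \cite{BH16}, we use non-normal conditional expectations onto amenable subalgebras, following Boutonnet--Carderi \cite{BC}, Ozawa \cite{Oz15} and Boutonnet--Houdayer \cite{BH18}. One can think of such an expectation as a measure on the Bass--Serre tree of $N$ together with its boundary. Mass on a vertex yields an intertwiner (Lemma \ref{L4}), and the main point is to rule out the boundary (Proposition \ref{P10}). Rigidity makes the Connes cocycle $[D\varphi:D\psi]_s$ almost scalar for a large set of times $s$, as in Connes' work on almost periodic states \cite{Co}. A limit of the modular flow along these times is a non-trivial deformation of $N$. A boundary measure would force this deformation to be inner on every $M_i$, always by the same unitary, which is impossible. For Theorem \ref{T2}(b), rigidity is replaced by Popa's spectral gap argument \cite{Po}, used as in Houdayer--Shlyakhtenko--Vaes \cite{HSV}. Both proofs rely on the criterion for conjugacy of states found in \cite{HSV}.

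\medskip
We refer to \cite{Ta} for modular theory. We work in the standard form, write $\xi_\chi$ for the vector implementing $\chi$, and put $\|x\|_\chi=\|x\xi_\chi\|$. The following standard facts are used without comment. We have $\E(\chi,\psi)^*=\E(\psi,\chi)$ and $\E(\chi,\psi)\E(\psi,\theta)\subset\E(\chi,\theta)$. If $x\in\E(\chi,\psi)$, then so is its polar part, $xx^*\in N_\chi$, $x^*x\in N_\psi$, and $\chi(\,\cdot\,x^*)$ is a positive multiple of $\psi(x^*\,\cdot\,)$. The vectors $x\xi_\psi$ with $x\in\E(\chi,\psi)$ are total in the closed span of the eigenvectors of $[D\chi:D\psi]_t\Delta_\psi^{it}$. Finally, $P(\psi)=\bigstar_jP(\psi_j)$ for a free product state.

\section{Non-normal expectations and free components}

Fix a free product $(N,\psi)=\bigstar_{j\in J}(N_j,\psi_j)$. Write $H=L^2(N)$, $\xi=\xi_\psi$, $\Delta=\Delta_\psi$ and $\sigma=\sigma^\psi$. Put $N_0=\C$ and $J_0=J\sqcup\{0\}$. For $j\in J_0$, let $E_j$ be the $\psi$-preserving expectation onto $N_j$ and $e_j$ its Jones projection. Let $\widehat E_j$ be the dual operator valued weight from $\langle N,e_j\rangle$ to $N$. Whenever a faithful positive $\chi\in N_*$ is given, we set
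$$u_t=[D\chi:D\psi]_t,\qquad U_t=u_t\Delta^{it}.$$
Then $\Ad U_t$ restricts to $\sigma^\chi_t$ on $N$ and to the modular group of $\chi\circ\widehat E_j$ on $\langle N,e_j\rangle$.

Recall that $Q\preceq_NN_j$ means the following. There are projections $e\in Q$ and $f\in N_j$, a unital normal $*$-homomorphism $\rho:eQe\to fN_jf$ whose image is with expectation, and a non-zero partial isometry $v\in eNf$ with $av=v\rho(a)$ for $a\in eQe$. We need five known results.

\begin{itemize}
\item[(F1)] \cite[Theorem 4.1]{Ue11a} A free product is the direct sum of a finite dimensional algebra and a diffuse one. The latter is a full, hence non-amenable, factor, unless there are just two components, both of dimension two. In that case it is of type I.
\item[(F2)] \cite[Theorem 3.2]{Ue11b} Suppose that $N$ is a type III factor. Let $\tau(N)$ be the weakest topology on $\R$ making the modular homomorphism $\R\to\mathrm{Out}(N)$ continuous. Then $\tau(N)$ is also the weakest topology making $t\mapsto\Delta^{it}$ strongly continuous.
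\item[(F3)] \cite[Proposition 2.7, Corollary B]{HUa} If $N_j$ is a diffuse factor, then $N_j'\cap N=\C$, and no amenable subalgebra with expectation contains $N_j$ properly. For arbitrary $N_j$, if $Q$ is diffuse and with expectation, then any $v$ as in the definition of $Q\preceq_NN_j$ satisfies $v^*v\in N_j$.
\item[(F4)] \cite[Theorem 2]{BH18} Let $Q\subset N$ be with expectation. If there is a non-zero normal $Q$-bimodular completely positive map $\langle N,e_j\rangle\to Q$, then $Q\preceq_NN_j$.
\item[(F5)] \cite[proof of Theorem 3.1]{HSV} Let $z\in N_\chi$ be a projection and $j\in J_0$. Suppose that a non-zero projection $e\leq z$ in $\langle N,e_j\rangle$ commutes with all $U_t$ and that $\widehat E_j(e)$ is bounded. Then there are a faithful positive $\theta\in(N_j)_*$ and a non-zero partial isometry $v\in\E(\theta\circ E_j,\chi)$ with $v^*v\leq z$.
\end{itemize}

We next fix notation on the Fock space. Put $N_j^\circ=\ker\psi_j$ and $H_j^\circ=\overline{N_j^\circ\xi}$. Then $H$ is the direct sum of $\C\xi$ and the spaces $H_{\mathbf j}=H^\circ_{j_1}\otimes\cdots\otimes H^\circ_{j_n}$ with $j_1\neq j_2\neq\cdots\neq j_n$. Let $\Pi_L$ be the projection onto the words of length at most $L$, and $p_j$ the projection onto the words that begin with the index $j$. For $L\geq1$, the algebra $\mathcal B_L=\bigoplus_{|\mathbf j|=L}B(H_{\mathbf j})$ acts on $H$ through the first $L$ letters, with unit $1-\Pi_{L-1}$.

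Let $\mathcal G_j$ (resp.\ $\mathcal F_j$) be spanned by $\xi$ and the words that do not begin (resp.\ end) with $j$. Then
$$H=L^2(N_j)\otimes\mathcal G_j=\mathcal F_j\otimes L^2(N_j),\qquad\langle N,e_j\rangle=B(\mathcal F_j)\mathbin{\bar\otimes}N_j .$$
For $\eta,\zeta\in L^2(N_j)$ we write $k_{\eta,\zeta}=|\eta\rangle\langle\zeta|\otimes1$ in the first decomposition. Thus $k_{a\xi,b\xi}=a(1-p_j)b^*$ for $a,b\in N_j$.

The algebraic free product $\mathcal A$ is spanned by $N_j$ and the elements $arb$, where $a,b\in N_j$ and $r$ is a reduced word that neither begins nor ends with $j$. For these,
\begin{equation}\label{Eq1}
E_j(arb)=0,\qquad p_jrp_j=0 .
\end{equation}
We also note that
\begin{equation}\label{Eq2}
qrq\notin N_j\quad\text{for every non-zero projection $q\in N_j$ and non-zero $r\in N_k^\circ$, $k\neq j$},
\end{equation}
because $qrq\xi=q\xi\otimes r\xi\otimes q\xi$ is non-zero and orthogonal to $L^2(N_j)$.

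In the bidual $B(H)^{**}$, define the projections
$$R_j=1-\sum_\eta k_{\eta,\eta}\quad(j\in J),\qquad R_0=1-\sum_{j\in J}p_j ,$$
where $\eta$ runs through an orthonormal basis of $L^2(N_j)$. The first sum is the support of the ideal of compact operators in $B(L^2(N_j))\otimes1$. So it does not depend on the basis, $R_j$ commutes with $N_j$, and $R_j\leq p_j$. All $R_j$ are fixed by $\Ad\Delta^{it}$. We have
\begin{equation}\label{Eq3}
R_jyR_j=E_j(y)R_j,\qquad y\in\mathcal A,\ j\in J_0 .
\end{equation}
For $j\in J$ this follows from \eqref{Eq1}. For $j=0$, it holds because $(1-p_k)y(1-p_l)=0$ when $y$ is a reduced word beginning with $k$ and ending with $l$.

\begin{lemma}\label{L4}
Let $\Psi$ be a unital completely positive map from $B(H)$ to a von Neumann algebra $B$, normal on $N$, and extend it normally to $B(H)^{**}$.
\begin{itemize}
\item[(1)] For each $j\in J_0$ there is a unique normal completely positive map $\Psi_j:\langle N,e_j\rangle\to B$ such that $\Psi_j(xe_jy)=\Psi(xR_jy)$ for all $x,y\in N$.
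\item[(2)] If $B=\C$ and $\Psi_j=0$ for all $j\in J_0$, then $\Psi$ restricts to a normal state on each $\mathcal B_L$. In particular, $\Psi(\Pi_L)=0$ for all $L$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $X$ be a finite dimensional subspace of the span of $1$ and the reduced words not ending with $j$ (of $\mathcal A$, if $j=0$). Choose a $\psi$-orthonormal basis $(w_k)$ of $X$. By \eqref{Eq3}, $R_jw_k^*w_lR_j=\delta_{kl}R_j$. Hence
$$\rho_X:\sum w_ka_{kl}e_jw_l^*\mapsto\sum w_ka_{kl}R_jw_l^*\qquad(a_{kl}\in N_j)$$
is a $*$-homomorphism on the corner of $\langle N,e_j\rangle$ cut by $f_X=\sum w_ke_jw_k^*$. These maps are compatible as $X$ grows, and $f_X\nearrow1$. For a normal state $\mu$ on $B$ we have
\begin{equation}\label{Eq4}
|\mu\Psi(xR_jy)|^2\leq\mu\Psi(xx^*)\,\mu\Psi(y^*y),\qquad x,y\in N .
\end{equation}
Therefore $\mu_X=\mu\Psi\rho_X(f_X\,\cdot\,f_X)$ is normal. For $X\subset Y$, the Cauchy--Schwarz inequality gives $\|\mu_Y-\mu_X\|\leq2(\mu_Y(1)-\mu_X(1))^{1/2}$, and $\mu_X(1)\leq1$ increases with $X$. So $(\mu_X)$ converges in norm for every $\mu$, and the limits define a normal completely positive map $\Psi_j$. The desired formula holds for $x,y\in\mathcal A$, and then for $x,y\in N$ by \eqref{Eq4}.

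(2) Let $\mathcal I$ be the set of $S\in B(H)^{**}$ with $\Psi(xSS')=0$ for all $x\in N$ and $S'\in B(H)^{**}$. It is a $\sigma$-weakly closed right ideal, stable under left multiplication by $N$. By hypothesis and the Cauchy--Schwarz inequality, it contains every $R_j$.

Let $C_L$ be the supremum in $B(H)^{**}$ of the finite rank projections of $\mathcal B_L$, and put $C_0=1$. Letting $\eta$ run through an orthonormal basis of $H_j^\circ$ contained in $N_j^\circ\xi$, we have
$$1-C_L=\sum_{j\in J_0}R_j+\sum_{j\in J}\sum_\eta k_{\eta,\xi}(1-C_{L-1})k_{\xi,\eta}.$$
If $\eta=a\xi$, then $k_{\eta,\xi}(1-C_{L-1})=a(1-C_{L-1})(1-p_j)$. By induction, $1-C_L\in\mathcal I$. Thus $\Psi(C_L)=1$, which is the assertion.
\end{proof}

The formula in (1) has three immediate consequences. If $\Psi$ is a conditional expectation onto $Q\subset N$, then $\Psi_j$ is $Q$-bimodular. If $\Psi$ is a state invariant under $\Ad U_t$, then $\Psi_j$ is invariant too. If $\Psi(1-z)=0$ for a projection $z\in N$, then $\Psi_j(1-z)=0$.

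Let $Q\subset N$ be amenable and globally invariant under $\sigma^\chi$, and let $E_Q$ be the $\chi$-preserving expectation. By injectivity, $E_Q$ extends to a conditional expectation $\Psi:B(H)\to Q$. After averaging $\sigma^\chi_{-t}\circ\Psi\circ\Ad U_t$ with an invariant mean, we may assume that $\chi\circ\Psi$ is invariant under $\Ad U_t$. We call such a $\Psi$ an \emph{invariant extension} of $E_Q$. Weak mixing will enter only through the following remark.

\begin{itemize}
\item[(W)] Let $\eta$ be orthogonal to all eigenvectors of a one-parameter unitary group on $\mathcal K$. Then every invariant positive functional on $B(\mathcal K)$ vanishes at $|\eta\rangle\langle\eta|$. Moreover, $\eta\otimes\zeta$ is orthogonal to all eigenvectors of any tensor product with a second one-parameter group.
\end{itemize}
Indeed, on the compact operators the functional is given by a trace class operator commuting with the group. The second statement holds because a convolution with a continuous measure is continuous.

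Part (2) of the next lemma adapts the absorption argument of \cite{Oz15,BH18}.

\begin{lemma}\label{L5}
Let $j\in J$, let $\theta\in(N_j)_*$ be faithful and positive, and put $\chi=\theta\circ E_j$. Let $q\in(N_j)_\theta$ be a projection with $q\,\E(\theta,\psi_j)=\{0\}$.
\begin{itemize}
\item[(1)] $q\,\E(\chi,\psi)=\{0\}$ and $q\,\E(\chi,\chi)\subset N_j$.
\item[(2)] Every amenable subalgebra $Q\subset qNq$ that is globally invariant under $\sigma^\chi$ lies in $N_j$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We have $u_t\in N_j$, so $U_t=U_t^j\otimes\Delta^{it}$ on $L^2(N_j)\otimes\mathcal G_j$, and $U^j$ has no eigenvector in $qL^2(N_j)$. By (W), $U$ has none in $qH$. Next, $\Delta_\chi^{it}\zeta=(U_t\zeta)u_t^*$. On $H\ominus L^2(N_j)=L^2(N_j)\otimes(\mathcal G_j\ominus\C\xi)$, the right action of $N_j$ involves only the second leg. So $\Delta_\chi^{it}$ has no eigenvector in $q(H\ominus L^2(N_j))$. This proves (1).

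(2) Adjoin $1-q$ to $Q$ and take an invariant extension $\Psi$ of $E_Q$. By (W) and the faithfulness of $\chi$, we have $\Psi(a(1-p_j)a^*)=0$ for $a\in qN_j$. Let $a\in qN_j$, $b\in N_jq$, and let $r$ be as in \eqref{Eq1}. Then
$$E_Q(arb)=\Psi(a(1-p_j)rb)+\Psi(ap_jr(1-p_j)b)=0$$
by the Cauchy--Schwarz inequality. Hence $E_Q=E_Q\circ E_j$ on $qNq$. For $x\in qQ$ this gives $\|x\|_\chi\leq\|E_j(x)\|_\chi$, so $x\in N_j$.
\end{proof}

Let $z\in N_\chi$ be a projection. We say that $\chi$ is \emph{elliptic under $z$} if, for some $j\in J_0$, there is a non-zero normal positive functional on $\langle N,e_j\rangle$ that is invariant under $\Ad U_t$ and vanishes at $1-z$. When $z=1$ we simply say \emph{elliptic}.

\begin{proposition}\label{P6}
If $\chi$ is elliptic under $z$, then one of the following holds.
\begin{itemize}
\item[(1)] $z\,\E(\chi,\psi)\neq\{0\}$.
\item[(2)] There are $j\in J$, a faithful positive $\theta\in(N_j)_*$ and a non-zero partial isometry $v\in\E(\theta\circ E_j,\chi)$ such that $v^*v\leq z$, $q=vv^*\in N_j$ and $q\,\E(\theta,\psi_j)=\{0\}$.
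\end{itemize}
\end{proposition}
\begin{proof}
By \cite[Theorem 5.12]{PT}, the functional has a density affiliated with the centralizer of $\chi\circ\widehat E_j$. A spectral projection of this density gives a non-zero projection $e\leq z$ commuting with all $U_t$, with $\chi(\widehat E_j(e))<\infty$. Then $\widehat E_j(e)$ is a positive operator affiliated with $zN_\chi z$. Let $r\neq0$ be its spectral projection for some interval $(0,n]$. Replacing $e$ by a non-zero spectral projection of $rer$ for some interval $[\delta,1]$, we may assume that $\widehat E_j(e)$ is bounded.

Take $\theta$ and $v$ from (F5). If $j=0$, then (1) holds. Otherwise let $q\in(N_j)_\theta$ be the support of $E_j(vv^*)$. If $q\,\E(\theta,\psi_j)$ contains some $x\neq0$, then $v^*x$ is a non-zero element of $z\,\E(\chi,\psi)$. If not, Lemma \ref{L5}(1) gives $vv^*\in N_j$, so $vv^*=q$ and (2) holds.
\end{proof}

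The next proposition generalizes the key step of \cite{Ue16} to arbitrary states.

\begin{proposition}\label{P7}
Let $Q\subset N$ be amenable and globally invariant under $\sigma^\chi$. If $v^*Qv'\not\subset P(\psi)$ for some $v,v'\in\E(\chi,\psi)$, then $Q\preceq_NN_j$ for some $j\in J$.
\end{proposition}
\begin{proof}
Suppose that $Q\not\preceq_NN_j$ for all $j\in J$, and let $\Psi$ be an invariant extension of $E_Q$. By (F4), $\Psi_j=0$ for $j\in J$. Let $v,v'\in\E(\chi,\psi)$. Since $U_tv$ is a scalar multiple of $v\Delta^{it}$, the functional $\chi\circ\Psi(v\,\cdot\,v^*)$ is invariant under $\Ad\Delta^{it}$. The same is true for $v'$.

Consider a reduced word $y=wcw'$ in which the letter $c\in N_j$ is orthogonal to $P(\psi_j)$. Choose an orthonormal basis of $L^2(N_j)$ consisting of vectors $\eta$ that lie in $L^2(P(\psi_j))$ or are orthogonal to it. Then
$$vyv'^*=vwR_jcw'v'^*+\sum_\eta vw\,k_{\eta,c^*\eta}\,w'v'^* .$$
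We claim that $\Psi$ kills every term. For the first one this is because $\Psi_j=0$. Suppose that $\eta\perp L^2(P(\psi_j))$. Then $wk_{\eta,\eta}w^*$ is the element of some $\mathcal B_L$ given by the rank one operator of the vector $w\xi\otimes\eta$. So (W) gives $\Psi(vwk_{\eta,\eta}w^*v^*)=0$, and the Cauchy--Schwarz inequality applies. If instead $\eta\in L^2(P(\psi_j))$, then $c^*\eta\perp L^2(P(\psi_j))$, and the same argument applies to $v'w'^*$ and $c^*\eta$.

Thus $E_Q(vyv'^*)=0$. For $a\in Q$ we get $\chi(avyv'^*)=0$, that is, $\psi(v'^*avy)=0$. The vectors $y\xi$ are total in $H\ominus L^2(P(\psi))$. Hence $v^*a^*v'\in P(\psi)$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We keep the notation of section 2 and start with two general lemmas.

\begin{lemma}\label{L8}
Let $Q\subset N$ be a type III subfactor, globally invariant under $\sigma^\chi$, with $Q'\cap N=\C$ and $Q\preceq_NN_j$. Then there are a faithful positive $\theta\in(N_j)_*$ and an isometry $V\in\E(\theta\circ E_j,\chi)$ such that $VQV^*\subset N_j$.
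\end{lemma}
\begin{proof}
Take $e,f,\rho,v$ as in the definition of $Q\preceq_NN_j$. As $Q$ is a type III factor, we may take $e=1$. Then $vv^*\in Q'\cap N$, so $V=v^*$ is an isometry. By (F3), $q=VV^*$ belongs to $\rho(Q)'\cap fN_jf$, and $VQV^*=\rho(Q)q\subset qN_jq$.

If $E'$ is a faithful normal expectation from $fN_jf$ onto $\rho(Q)$, then $E'(q)$ is a scalar. So $x\mapsto E'(q)^{-1}E'(E_j(x))q$ is a faithful normal expectation from $qNq$ onto $VQV^*$. By irreducibility it is the only one \cite[Proposition IX.4.3]{Ta}, so it equals $VE_Q(V^*\,\cdot\,V)V^*$. Therefore $\chi(V^*\,\cdot\,V)=\theta_0\circ E_j$ for a positive $\theta_0\in(N_j)_*$ with support $q$. Let $\theta$ be the sum of $\theta_0$ and a positive functional with support $1-q$.
\end{proof}

The second lemma is a form of the control of relative commutants in \cite{IPP}.

\begin{lemma}\label{L9}
Let $(N_j,\psi_j)\subset(\widetilde N_j,\widetilde\psi_j)$ be inclusions with state-preserving expectations. Put $(\widetilde N,\widetilde\psi)=\bigstar_j(\widetilde N_j,\widetilde\psi_j)$, and let $E_N$ be the $\widetilde\psi$-preserving expectation onto $N$. If $\chi$ is not elliptic, then the centralizer of $\widetilde\chi=\chi\circ E_N$ is $N_\chi$.
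\end{lemma}
\begin{proof}
Put $K_j=L^2(\widetilde N_j)\ominus L^2(N_j)$. Sorting words by their first letter in some $K_j$, we get
$$L^2(\widetilde N)\ominus H=\bigoplus_{j\in J}\mathcal F_j\otimes K_j\otimes\widetilde{\mathcal G}_j .$$
Each summand is an $N$-bimodule. Since $K_j$ is an $N_j$-module, $\langle N,e_j\rangle=B(\mathcal F_j)\mathbin{\bar\otimes}N_j$ has a normal representation $\lambda_j$ on the $j$th summand. It extends the left action of $N$ and commutes with the right action. From $\Delta_{\widetilde\chi}^{it}\zeta=u_t(\Delta_{\widetilde\psi}^{it}\zeta)u_t^*$ we obtain $\Ad\Delta_{\widetilde\chi}^{it}\circ\lambda_j=\lambda_j\circ\Ad U_t$. A non-zero $\Delta_{\widetilde\chi}^{it}$-invariant vector in the $j$th summand would therefore make $\chi$ elliptic. So all invariant vectors lie in $H$.
\end{proof}

We come to the central step.

\begin{proposition}\label{P10}
Let $\varphi$ be a state on $N$ such that $(N,\varphi)=\bigstar_{i\in I}(M_i,\varphi_i)$, where $M_i\cong R_\infty$ and $(\varphi_i)$ is a rigid family of weakly mixing states. Then $\varphi$ is elliptic.
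\end{proposition}
\begin{proof}
Suppose that $\varphi$ is not elliptic, and let $u_t$ and $U_t$ refer to $\chi=\varphi$. Note that $N$ is a full type III factor and $N_\varphi=\C$.

\medskip
The first step is to find a non-trivial positive limit of the modular flow. We apply (F2) to both decompositions of $N$. If $s_n\to0$ in $\tau(N)$, it shows that $\Ad u_{s_n}=\sigma^\varphi_{s_n}\circ\sigma_{-s_n}\to\mathrm{id}$. By fullness \cite{Co}, $u_{s_n}\to1$ modulo scalars. Hence there are a $\tau(N)$-neighborhood $\mathcal O$ of $0$ and scalars $\gamma_s$ of modulus one with
\begin{equation}\label{Eq5}
\|u_s^*-\overline{\gamma}_s\|_\varphi\leq1/4,\qquad s\in\mathcal O .
\end{equation}
Choose a neighborhood $\mathcal O_0$ with $\mathcal O_0-\mathcal O_0\subset\mathcal O$, and let $G$ be the closure of $\{\Delta^{it}:t\in\R\}$ in the unitary group of $H$.

Suppose that the weak closure of $\{\Delta^{is}:s\in\mathcal O_0\}$ consisted of unitaries. It would then be a compact neighborhood of $1$ in $G$. By Weil's lemma \cite[Theorem 9.1]{HR}, either $\tau(N)$ would be the usual topology or $G$ would be compact. The former contradicts rigidity. The latter makes $\tau(N)$ precompact, and hence $\varphi$ almost periodic, which is also false.

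So this weak closure contains a non-unitary normal contraction $T_0$. The operator $T=T_0^*T_0$ lies in the weak closure of $\{\Delta^{is}:s\in\mathcal O\}$. We thus obtain $s_n\in\mathcal O$ with
$$\Delta^{is_n}\to T\ \text{ weakly},\qquad0\leq T\leq1,\qquad T\neq1 .$$
On $H_{\mathbf j}$, $T$ is the tensor product of its restrictions to the spaces $H^\circ_{j_k}$.

\medskip
The second step is to construct a unitary in the Ocneanu ultrapower $N^\omega$. We have $\sigma_t^{\psi^\omega}=(\sigma_t)^\omega$ \cite[Theorem 4.1]{AH}, and we keep the notation $\sigma_t$ for this flow. Put
$$\alpha(x)=(\sigma_{s_n}(x))^\omega\quad(x\in N),\qquad y=(\overline\gamma_{s_n}u_{s_n})^\omega .$$
These sequences do define elements of $N^\omega$, since $\sigma_s$ preserves $\psi$ and $\Ad u_s\circ\sigma_s$ preserves $\varphi$. The map $\alpha$ is a state-preserving embedding that commutes with $\sigma_t$.

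The algebras $\widetilde N_j=N_j\vee\alpha(N_j)\subset N_j^\omega$ are $\sigma$-invariant, and they are free \cite[Proposition 4]{Ue03}. Let $\widetilde N$ be the algebra they generate and $\widetilde E$ the $\psi^\omega$-preserving expectation onto it. It also preserves $\varphi^\omega=\varphi\circ E_N$. Define
$$\Gamma_t(x)=u_t\,\sigma_t(x)\,\alpha(u_t)^*,\qquad x\in N^\omega .$$
The cocycle identity $u_t\sigma_t(u_s)=u_s\sigma_s(u_t)$ says that $\Gamma_t(y)=y$. So $b=\widetilde E(y)$ is fixed by $\Gamma$, and \eqref{Eq5} gives $\|b^*-1\|_{\varphi^\omega}\leq1/4$.

Apply Lemma \ref{L9} to $N\subset\widetilde N$ and to $\alpha(N)\subset\widetilde N$. It shows that both flows $\Ad u_t\circ\sigma_t=\sigma_t^{\varphi^\omega}$ and $\Ad\alpha(u_t)\circ\sigma_t$ are ergodic on $\widetilde N$. Hence $bb^*$ and $b^*b$ are scalars, and $v=b/\|b\|$ is a $\Gamma$-invariant unitary of $\widetilde N$.

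\medskip
The third step is to prove that $v\alpha(a)v^*=a$ for $a\in M_i$, for each fixed $i$. Let $\Psi$ be an invariant extension of $E_{M_i}$ and put $\Omega=\varphi\circ\Psi$. Let $\iota:H\to L^2(\widetilde N)$ be the inclusion. Let $A_L:H\to L^2(\widetilde N)$ be the isometry that applies $\alpha$ to the first $L$ letters of a word and leaves the remaining letters unchanged. It intertwines the modular groups of $\psi$ and $\psi^\omega$. Using a Banach limit, define
$$F(x)=\operatorname*{Lim}_{L}\ \Omega(\iota^*xA_L),\qquad x\in\widetilde N .$$
Since $\iota^*xx^*\iota=E_N(xx^*)$, we have $|F(x)|\leq\|x^*\|_{\varphi^\omega}$. In particular $F$ is normal.

Let $c\in N_j$. The isometry $A_L^j=A_L+(A_{L+1}-A_L)p_j$ is the tensor product of $\alpha$ on $L^2(N_j)$ with $A_L$ on $\mathcal G_j$. Hence $A_L^jc=\alpha(c)A_L^j$. By shift invariance, replacing $A_L$ with $A_L^j$ does not change any Banach limit of the form $\operatorname{Lim}_L\Omega(S'A_LS)$ with $S,S'$ bounded. Therefore
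$$\operatorname*{Lim}_L\ \Omega(\iota^*xA_LcS)=\operatorname*{Lim}_L\ \Omega(\iota^*x\alpha(c)A_LS),\qquad x\in\widetilde N,\ S\in B(H).$$
By iteration this holds for $c\in\mathcal A$. When $S=1$, both sides are $\sigma$-strongly continuous in $c$, so
\begin{equation}\label{Eq6}
\operatorname*{Lim}_L\ \Omega(\iota^*xA_Lc)=F(x\alpha(c)),\qquad x\in\widetilde N,\ c\in N .
\end{equation}
Now $\Omega$ is invariant under $\Ad U_t$, and $U_t\iota^*xA_LU_t^*=\iota^*u_t\sigma_t(x)A_Lu_t^*$. Also, $\Omega(aS)=\Omega(S\sigma^\varphi_{-\mathrm i}(a))$ for analytic $a\in M_i$, by the bimodularity of $\Psi$ and the KMS condition. Together with \eqref{Eq6}, these facts give
\begin{equation}\label{Eq7}
F\circ\Gamma_t=F,\qquad F(ax)=F\big(x\,\alpha(\sigma^\varphi_{-\mathrm i}(a))\big).
\end{equation}

We claim that $F(1)\geq3/4$. Since $\varphi$ is not elliptic, all $\Omega_j$ vanish. By Lemma \ref{L4}(2), $\Omega$ is given on $\mathcal B_L$ by a density matrix $d$ on $\bigoplus_{|\mathbf j|=L}H_{\mathbf j}$. The operator $\iota^*A_L$ applies $T$ to the first $L$ letters, so $\Omega(\iota^*A_L)=\Tr(dT)$. For $s\in\mathcal O$, \eqref{Eq5} and the invariance of $\Omega$ give $\|\Omega\circ\Ad\Delta^{is}-\Omega\|\leq1/2$. By the Powers--St\o rmer inequality,
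$$\Tr(d^{1/2}\Delta^{is}d^{1/2}\Delta^{-is})\geq3/4 .$$
On Hilbert--Schmidt operators, $\Delta^{is_n}\otimes\overline{\Delta^{is_n}}$ converges weakly to $T\otimes\overline T$. Hence
$$3/4\leq\Tr(d^{1/2}Td^{1/2}T)\leq\Tr(dT).$$
This holds for every $L\geq1$ and proves the claim.

It follows that $|F(b)|\geq F(1)-\|b^*-1\|_{\varphi^\omega}\geq1/2$, so $F(v)\neq0$. By \eqref{Eq7}, the normal functional $x\mapsto F(xv)$ on $\widetilde N$ is invariant under the ergodic flow $\sigma^{\varphi^\omega}$. Thus $F(xv)=F(v)\varphi^\omega(x)$. For analytic $a\in M_i$ and $a'=\sigma^\varphi_{-\mathrm i}(a)$, the second identity in \eqref{Eq7} now gives
$$\varphi^\omega(xa')=\varphi^\omega(ax)=F(v)^{-1}F(xv\alpha(a'))=\varphi^\omega(x\,v\alpha(a')v^*),\qquad x\in\widetilde N .$$
So $v\alpha(a')v^*=a'$, and the third step is complete.

\medskip
The unitary $v$ does not depend on $i$, so $v\alpha(a)v^*=a$ for all $a\in N$. Put $w=yv^*$. Since $y$ and $v$ are fixed by $\Gamma$, the unitary $w$ lies in the centralizer of $\varphi^\omega$. Moreover,
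$$waw^*=y\alpha(a)y^*=(\sigma^\varphi_{s_n}(a))^\omega,\qquad a\in N .$$
Represent $w$ by unitaries $w_n$. Then $\lim_{n\to\omega}\|w_n\varphi-\varphi w_n\|=0$ by \cite[Lemma 4.36]{AH}. Thus the automorphisms $\Ad w_n^*\circ\sigma^\varphi_{s_n}$ converge pointwise to the identity along $\omega$ and asymptotically preserve $\varphi$. So they converge to the identity in $\mathrm{Aut}(N)$. This means that $s_n\to0$ in $\tau(N)$ along $\omega$. By (F2) we get $T=1$, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{T1}.}
Identify $M$ with $N$ through $\pi$. We have $P(\varphi)=\C$.

We first show that $\E(\varphi,\psi)\neq\{0\}$. This is trivial in case (1). In case (2), $\varphi$ is elliptic by Proposition \ref{P10}, so it suffices to exclude the second alternative of Proposition \ref{P6}. There $v^*v=1$, because $N_\varphi=\C$. Lemma \ref{L5}(2) then gives $vM_iv^*\subset N_j$ for all $i$. Thus $qNq\subset N_j$, contrary to \eqref{Eq2}.

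Choose a non-zero $v\in\E(\varphi,\psi)$. We may normalize it so that $vv^*=1$. Since $vP(\psi)v^*\subset P(\varphi)=\C$, we have $v^*M_iv\not\subset P(\psi)$. By Proposition \ref{P7}, $M_i\preceq_NN_j$ for some $j=j(i)$.

Take $\theta$ and $V$ from Lemma \ref{L8}, which applies by (F3), and put $q=VV^*\in N_j$. As $Vv$ is a non-zero element of $q\,\E(\theta\circ E_j,\psi)$, Lemma \ref{L5}(1) provides a non-zero $x\in q\,\E(\theta,\psi_j)$. We have $V^*xx^*V\in N_\varphi=\C$, so we may assume that $xx^*=q$. Then $V_i=x^*V$ is an isometry with
$$V_i\in\E(\psi,\varphi),\qquad V_iM_iV_i^*\subset N_{j(i)} .$$

The projection $q_i=V_iV_i^*\in N_{j(i)}$ is minimal in $P(\psi)$, because $V_i^*P(\psi)V_i\subset P(\varphi)$. By \eqref{Eq2}, this forces $P(\psi_k)=\C$ for all $k\neq j(i)$. Suppose that $P(\psi)\neq\C$. Then $j(i)=j$ is independent of $i$, and $P(\psi)\subset N_j$. Fix $i_0\in I$. Since $V_{i_0}V_i^*\in P(\psi)$, we get $V_{i_0}M_iV_{i_0}^*\subset N_j$ for all $i$. Hence $q_{i_0}Nq_{i_0}\subset N_j$, again contrary to \eqref{Eq2}.

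So $P(\psi)=\C$, and the $V_i$ are scalar multiples of a single unitary $w\in\E(\psi,\varphi)$. Thus $\psi\circ\Ad w=\varphi$ and $wM_iw^*\subset N_{j(i)}$ for all $i$. Since $N_\varphi=\C$, the first condition determines $w$ up to a scalar. In case (1), $w$ is itself a scalar.

Finally, put $I_j=\{i:j(i)=j\}$ and $L_j=\C\vee\bigvee_{i\in I_j}wM_iw^*\subset N_j$. The reduced words in the $L_k$, together with $1$, span a dense subalgebra of $N$, and $E_j$ maps this subalgebra into $L_j$. Hence $N_j=L_j$. \qed

\section{Proof of Theorem \ref{T2}}

The next lemma takes the place of Proposition \ref{P10}. It is Popa's spectral gap argument \cite{Po} for the deformation of \cite{IPP}; compare \cite[Theorem E]{HSV}.

\begin{lemma}\label{L11}
Let $\chi$ be a state on $N$, and let $z$ be a central projection of $N_\chi$ such that $N_\chi z$ is not amenable. Then $\chi$ is elliptic under $z$.
\end{lemma}
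\begin{proof}
Let $\mathfrak m$ be an invariant mean on $\R$, and put $\eta_t=\chi(z)^{-1/2}U_tz\xi_\chi$. Each $\eta_t$ induces the same state $\chi_z=\chi(z\,\cdot\,z)/\chi(z)$ on $N$. So $\Omega(S)=\mathfrak m_t\langle S\eta_t,\eta_t\rangle$ is an $\Ad U_t$-invariant state on $B(H)$, normal on $N$, with $\Omega(1-z)=0$. Suppose that $\chi$ is not elliptic under $z$. Then Lemma \ref{L4} gives $\Omega(\Pi_L)=0$ for all $L$.

Let $\widehat N=N\star L(\mathbb F_J)$, with generators $g_j=\exp(\mathrm ih_j)$, $-\pi\leq h_j\leq\pi$. Let $\beta_r$ be the automorphism that acts on each $N_j\vee\{g_j\}''$ as $\Ad\exp(\mathrm irh_j)$. It preserves the free product state, commutes with its modular group $\sigma$, and tends to the identity as $r\to0$. Let $B_r$ be its unitary implementation and $e_N$ the projection onto $H$. On words of length $n$ in $H$, the operator $e_NB_r$ is multiplication by $(\sin\pi r/\pi r)^{2n}$. Hence $\mathfrak m_t\|e_NB_r\eta_t\|^2=0$ for $0<r<1$.

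The $N$-bimodule $L^2(\widehat N)\ominus H$ is a multiple of the coarse one. So its left action extends to a representation $\lambda$ of $B(H)$ that commutes with the right action. Put $\zeta_{r,t}=(1-e_N)B_r\eta_t$, and define states on $B(H)$ by
$$\Phi_r(S)=\mathfrak m_t\langle\lambda(S)\zeta_{r,t},\zeta_{r,t}\rangle .$$
For $x\in N$ we have $\Phi_r(x)=\chi_z(E_N(\beta_{-r}(x)))\to\chi_z(x)$ as $r\to0$.

Let $a\in N_\chi$ be a unitary. From $a\eta_0=\eta_0a$ we get $a\eta_t=\eta_t\sigma_t(a)$. With $c_r=\beta_{-r}(a)-a$, this yields
$$\|a\zeta_{r,t}-\zeta_{r,t}\sigma_t(a)\|\leq\|c_r\eta_t\|+\|\eta_t\sigma_t(c_r)\|=\|c_r\eta_0\|+\|\eta_0c_r\| .$$
The right-hand side is independent of $t$ and tends to $0$ with $r$. So any limit point of $\Phi_r$ as $r\to0$ is an $N_\chi$-central state on $B(H)$ extending $\chi_z$. Thus $N_\chi z$ is amenable, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{T2}.}
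Identify $M$ with $N$, and put $P=P(\varphi)$ and $P_i=P(\varphi_i)$. Let $f$ be the supremum of the left supports of the elements of $\E(\varphi,\psi)$. It is a central projection of $P$. We first claim that
\begin{equation}\label{Eq8}
d_i=E_{M_i}(f)\in P_i\quad\text{is non-singular for every }i\in I .
\end{equation}
In case (a) we have $f=1$, so consider case (b). Let $z\neq0$ be the largest central projection of $M_\varphi$ such that $M_\varphi z$ has no amenable summand. By Lemma \ref{L11}, Proposition \ref{P6} applies. In its second alternative, Lemma \ref{L5}(1) would give $vM_\varphi v^*=q(N_j)_\theta q$. This algebra is amenable, which contradicts $v^*v\leq z$. So there is a non-zero partial isometry $x\in z\,\E(\varphi,\psi)$. Note that $x^*M_\varphi x$ is a non-amenable corner of $N_\psi$. Hence hypothesis (b), like (a), is symmetric in $M$ and $N$.

The algebra $P$ is not amenable, while each $P_k$ is. So at least two $P_k$ are non-trivial, and by (F1), $P=P_d\oplus P_c$ with $P_d$ finite dimensional and $P_c$ a factor. As $z\in P_c$ and $fz\neq0$, we have $1-f\in P_d$. Let $s\in P_i$ be the kernel projection of $d_i$. Then $sf=0$, so $s\neq1$ and $sPs$ is finite dimensional. Choose a non-zero $r\in P_k\cap\ker\varphi_k$ with $k\neq i$. If $s\neq0$, the longest word in the expansion of $(srs)^n$ has length $2n+1$, so these elements are linearly independent. Hence $s=0$, and \eqref{Eq8} holds.

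Fix $i\in I'$ and a non-zero $c\in M_i$ orthogonal to $P_i$. We have $f-d_i\in P\cap\ker E_{M_i}$, and $P_icP_i\subset\ker\varphi_i$. So freeness gives $E_{M_i}(fcf)=d_icd_i$, which is non-zero by \eqref{Eq8}. Hence $vv^*cv'v'^*\neq0$ for some $v,v'\in\E(\varphi,\psi)$. This element is orthogonal to $P$, so $v^*cv'\notin P(\psi)$. By Proposition \ref{P7} and Lemma \ref{L8}, there are an index $j=\kappa(i)$ and an isometry $V$ with $VM_iV^*\subset N_j$. Since $N_j$ is a type III factor, we can replace $V$ by a unitary $w_i$. As $N_j$ is amenable, (F3) gives $w_iM_iw_i^*=N_j$.

Let $\theta$ be the state on $N_j$ obtained by transporting $\varphi_i$. By uniqueness of the expectation onto $N_j$, we have $\varphi\circ\Ad w_i^*=\theta\circ E_j$. Let $g$ be the supremum of the left supports of the elements of $\E(\theta,\psi_j)$. Lemma \ref{L5}(1) gives $(1-g)w_i\,\E(\varphi,\psi)=\{0\}$, that is, $f\leq w_i^*gw_i\in M_i$. So $g=1$ by \eqref{Eq8}. Exchanging $M$ and $N$, we see that the right supports also have supremum $1$. Thus $\theta$ and $\psi_j$ are commensurable.

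If $\psi_j$ were almost periodic, then $xx^*N_jx'x'^*\subset P(\theta)$ for all $x,x'\in\E(\theta,\psi_j)$, and $\theta$ would be almost periodic too. Hence $\kappa(i)\in J'$.

By symmetry, each $N_j$ with $j\in J'$ is unitarily conjugate to some $M_i$ with $i\in I'$. It remains to note that distinct components are never unitarily conjugate. Indeed, for $i\neq k$, $L^2(M)$ is a multiple of the coarse $M_k$-$M_i$-bimodule. A conjugacy would embed the trivial $M_i$-bimodule in a multiple of the coarse one, forcing $M_i$ to be of type I. So $\kappa$ is a bijection, and it is unique. \qed

\medskip\noindent{\it Proof of Corollary \ref{C3}.}
In case (i), apply Theorem \ref{T1}. By (F1), each $I_j$ is a singleton, so the number of components is an invariant. Moreover, $\mathrm{Out}(M)\cong\mathrm{Aut}_\varphi(M)$, and this group consists of the permutations of the components composed with free products of $\varphi_0$-preserving automorphisms.

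In case (ii), suppose that the $m$th and $n$th free powers are isomorphic, with $m>n\geq2$. The centralizer of the former contains a free product $\C^2\star\C^2\star\C^2$, which is not amenable by (F1). So Theorem \ref{T2}(b) gives $m=n$, a contradiction. \qed

\section{Concluding Remarks}

Rigidity was used only to produce the contraction $T$ in Proposition \ref{P10}. If the $\varphi_i$ are mixing, no such limit exists near the identity, and our method gives only the state-preserving statement of Theorem \ref{T1}(1). The following therefore remains open.

\begin{question}
Does Theorem \ref{T1}{\rm(2)} hold for every family of weakly mixing states? In particular, are the factors $(R_\infty,\varphi_0)^{\star m}$ pairwise non-isomorphic when $\varphi_0$ is mixing?
\end{question}

The families left open form a meager set, as the next proposition shows. We give the Polish space $\mathcal S$ of faithful normal states on $R_\infty$ the norm topology.

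\begin{proposition}\label{P13}
For every non-empty countable set $I$, the rigid families of weakly mixing states form a dense $G_\delta$ subset of $\mathcal S^I$.
\end{proposition}
\begin{proof}
The states with trivial centralizer form a dense $G_\delta$ subset of $\mathcal S$, by a theorem of Marrakchi and Vaes \cite{MV}. Enumerate $I$, and fix a strongly dense sequence $(x_l)$ in the unit ball of $R_\infty$. Let $O_k$ be the set of families for which there is $t\geq k$ such that
$$\|\sigma_t^{\varphi_i}(x_l)-x_l\|_{\varphi_i}<1/k$$
for all $l\leq k$ and the first $k$ indices $i$. This set is open, because $\sigma^\varphi_t(x)$ depends strongly continuously on $\varphi\in\mathcal S$. By recurrence, it contains every family of almost periodic states. Such families are dense, since every unitary orbit is dense in $\mathcal S$ \cite{CS}. Finally, $\bigcap_kO_k$ is the set of rigid families.
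\end{proof}

We close with an explicit example. Let $\mu$ be the law of $\sum_{n\geq2}\varepsilon_n/n!$, where the $\varepsilon_n\in\{0,1\}$ are independent and uniformly distributed. Let $\varphi_0$ be the quasi-free KMS state on the CAR algebra over $L^2(\mu)$ whose one-particle Hamiltonian is multiplication by the variable. It is weakly mixing because $\mu$ is continuous, so it generates $R_\infty$. It is rigid along $t_n=2\pi\,n!$. Hence Corollary \ref{C3}(i) applies to it.

\end{document}
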